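\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{algorithm}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sse}{\subseteq}
\newcommand{\sm}{\setminus}

\title{Stochastic Probing over Time, with an Application to Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a minimum-latency form of stochastic probing. There are $n$ weighted
elements, all of which must be probed. A probed element stays active for a random
duration and cannot be dropped early. The durations are independent, with known
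but arbitrary distributions. In every run and at every time $t$:
\begin{itemize}
\item at most $m$ elements are active (the inner constraint), and
\item the set probed so far lies in $t$ times a given packing polyhedron (the
  outer constraint).
\end{itemize}
The goal is to minimize the expected weighted sum of completion times. We give a
polynomial-time policy whose cost is within a polylogarithmic factor of the best
adaptive policy, and which violates neither constraint. As an application, we
obtain a polylogarithmic approximation for stochastic scheduling on identical
machines, $P\,|\,r_j\,|\,\E[\sum w_jC_j]$, with no assumption on the distributions
and no extra machines. The earlier polynomial-time guarantees known to us grow
polynomially with the coefficient of variation or with $m$, even for unit weights
and Bernoulli jobs.
\end{abstract}

\section{Introduction}

In the stochastic probing problem of Gupta and Nagarajan~\cite{GN13}, an algorithm
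learns about an element only by committing to it. An outer constraint limits the
elements that are probed, and an inner constraint limits those that turn out to be
active. That work belongs to a line of research on approximating optimal adaptive
policies, which goes back to the work of M\"ohring, Schulz and Uetz~\cite{MSU99}
on stochastic scheduling. For probing, the approximation ratios do not depend on
the distributions. For scheduling, finding comparable ratios has been a central
open problem~\cite{IMP15,GMZ23}. We approach it by adding time to the probing
model.

The \emph{minimum-latency probing} problem has a universe $V$ of $n$ elements with
weights $w_e>0$ and independent random \emph{durations} $X_e\ge0$. If $e$ is probed
at time $t$, it is \emph{active} until its completion time $C_e=t+X_e$. We know the
distribution of $X_e$, but we learn its value only when $e$ completes. The inner
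constraint is a uniform matroid of rank $m\ge2$: there are $m$ \emph{slots}, each
active element holds one, and a probe requires a free slot. The outer constraint is
a downward-closed polyhedron $\cP\sse\mathbb R_+^V$: at each time $t>0$, the
indicator vector of the probed set must lie in $t\cP$. We must probe every element,
and we wish to minimize $\E[\sum_e w_eC_e]$.

At a fixed time scale $T$, this resembles the problem in~\cite{GN13}. A probe of
$e$ removes a slot with probability $\Pr[X_e>T]$, and otherwise it uses up part of
a knapsack of time. The rounding in~\cite{GN13} scales down an LP solution to make
room in the inner constraint. For a latency objective we cannot afford such room.
Suppose that $\log n\ll m\ll n$, and that each element has unit weight, duration
$1$ with probability $0.9m/n$, and duration $0$ otherwise. With $m$ slots and no
outer constraint the cost is $O(m)$. With $0.8m$ slots it is $\Omega(n)$.

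\subsection{Our Results}

Our main result holds for all distributions and all outer constraints.

\begin{theorem}[Minimum-Latency Probing]\label{thm:main}
There is a randomized polynomial-time policy for minimum-latency probing whose
expected cost is $O(\log^{11}n)$ times that of the optimal adaptive policy.
\end{theorem}

It follows by combining two algorithms. The first is non-adaptive.

\begin{theorem}[Few Slots]\label{thm:few}
One can compute in polynomial time an order on $V$ such that probing in this order
is an $O((m+\log n)\log^2n)$-approximation.
\end{theorem}

The second algorithm, which is our main contribution, removes the dependence
on~$m$.

\begin{theorem}[Many Slots]\label{thm:many}
There is a threshold $m_0=O(\log^9n)$ such that, for $m\ge m_0$, there is a
randomized polynomial-time $O(\log^7n)$-approximation.
\end{theorem}

A linear program sees only the expected number of slots held by long elements. The
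true number differs from this by about $\sqrt m$. When the slots are nearly full,
this difference can change the cost by a polynomial factor, and the optimal policy
can react to it. We handle this in three steps.

First, we group the time scales into short \emph{epochs}. In an epoch where the
slots are nearly full, every policy that has made enough progress must have probed
almost the same ``core'' of elements. So one random number, the \emph{offset} of
the core, describes the error of the LP at all scales of the epoch and for all such
policies. Second, we solve an LP for each of $O(\log n)$ guesses of the offset. We
probe the part of the core on which all the solutions agree, observe the offset,
and then follow the matching solution. Third, this costs a safety margin of about
$\sqrt{m/\log n}$ slots. Shifting the offset by that amount changes its relevant
tail probabilities by only a constant factor, so the margin is affordable.

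We do not obtain a constant ratio, and our proof is specific to uniform inner
matroids. We have not tried to optimize the exponents.

\subsection{Applications}

{\bf Stochastic Scheduling.} There are $n$ jobs with weights, release dates $r_j$
and independent random processing times. They must be run without preemption on $m$
identical machines, so as to minimize the expected weighted sum of completion
times. This is our problem with machines as slots and
$\cP=\{x\ge0: r_jx_j\le1\ \forall j\}$.

\begin{corollary}\label{cor:sched}
For any $m\ge2$ and arbitrary independent processing times,
$P\,|\,r_j\,|\,\E[\sum w_jC_j]$ has a randomized polynomial-time
$O(\log^{11}n)$-approximation.
\end{corollary}

The ratios in~\cite{MSU99} and in later work such as~\cite{SSU16} are linear in
$\max_j \mathrm{Var}[X_j]/\E[X_j]^2$, which is unbounded. The distribution-free
bounds that we know of are for unit weights. Im, Moseley and Pruhs~\cite{IMP15}
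obtained $O(\log^2n+m\log n)$, and a polylogarithmic ratio with $(1+\epsilon)m$
machines. For Bernoulli jobs, which take a single nonzero value, Gupta, Moseley and
Zhou~\cite{GMZ23} obtained $\tilde O(\sqrt m)$, and Antoniadis et
al.~\cite{AHSU25} obtained $O(\log n)$ in quasi-polynomial time.

\smallskip
{\bf Budgets on Probes.} The outer constraint can also model resources that accrue
over time and are spent on probes. We may take $\cP$ to be the LP relaxation of any
intersection of matroids and knapsacks, as in~\cite{GN13}, together with release
dates. The ratio does not depend on the number of these constraints.

\subsection{Other Related Work}

Dean, Goemans and Vondr\'ak~\cite{DGV04} introduced adaptivity gaps for stochastic
packing, and used truncated means to bound adaptive policies. Adaptivity gaps for
probing under general outer constraints are studied in~\cite{GNS17,BSZ19,RS26}.
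These results concern the weight collected. They do not bound the weight left over,
which is what determines latency.

Several of our tools come from earlier work. Setting aside the jobs most likely to
be long, separately at each scale, is an idea from~\cite{IMP15,GMZ23}.
Sections~\ref{sec:order} and~\ref{sec:few} adapt it to weights and outer
constraints. Linear programs over geometric time intervals are standard~\cite{HSSW97},
and constraints on the expected number of busy machines appear in~\cite{SSU16}. The
identity in Lemma~\ref{lem:shift} is of the kind used in the Stein--Chen method.

\subsection{Preliminaries}

{\bf Input and Policies.} The distributions have finite support and are listed
explicitly. The polyhedron $\cP$ is rational, has a separation oracle, and contains
a strictly positive vector. A policy may use everything it has observed, may toss
coins, and may leave slots idle. We fix an arbitrary policy $\Pi$ of finite
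expected cost $\opt$ and compare our policies to it. We may assume $m\le n$. We use
$n$ only as an upper bound on $|V|$, so we may also assume that $n$ is large.

For $x\ge0$, let
\[
\|x\|=\inf\{t>0:x\in t\cP\},\qquad
\|x\|_+=\max\big\{\|x\|,\ \max_e 4\E[X_e]\,x_e\big\}.
\]
Both functions are monotone, subadditive and positively homogeneous. We identify
sets with their indicator vectors, so the set $Q$ probed by time $t$ must satisfy
$\|Q\|\le t$. Let $\rho_e=\|\{e\}\|_+$. Elements with $\rho_e=0$ can be probed at
time $0$ for free, and we remove them. We scale the weights so that
$\sum_ew_e\rho_e=1$. Since $\rho_e\le4\E[C_e]$, we have $\opt\ge1/4$.

\smallskip
{\bf Scales.} For an integer $i$, an element is \emph{$i$-long} if $X_e>2^i$, and
\emph{$i$-short} otherwise. Define
\[
N_i(e)=\mathbf 1(X_e>2^i),\quad M_i(e)=\min\{X_e/2^i,1\},\quad
p_i(e)=\E[N_i(e)],\quad \mu_i(e)=\E[M_i(e)].
\]
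All four are non-increasing in $i$. For any function $f$ on $V$ we write
$f(S)=\sum_{e\in S}f(e)$.

Let $Q_i$ be the set that $\Pi$ probes by time $2^i$. In every run,
\begin{equation}\label{eq:slots}
N_i(Q_i)\le m,\qquad M_i(Q_i)\le2m,\qquad
M_i(Q_i\sm Q_{i-1})\le2\big(m-N_i(Q_{i-1})\big).
\end{equation}
Indeed, an $i$-long element holds its slot beyond time $2^i$. Among the elements of
$Q_i$ in one slot, all but the last fit into $[0,2^i]$, so each slot contributes at
most $2$ to $M_i$. Finally, the slots held by $i$-long elements of $Q_{i-1}$
receive no element of $Q_i\sm Q_{i-1}$.

\smallskip
{\bf Concentration.} Let $\lambda=\lceil1000\ln n\rceil$ and
$\Delta=\lceil2\sqrt{\lambda m}\rceil+3\lambda$. We write \emph{w.h.p.} for ``with
probability $1-O(n^{-90})$''. A random set $S$ is \emph{blind} if the membership of
each $e$ is a function of $e$ and of the time at which $\Pi$ probes $e$. Fixed sets
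are blind, as are the sets $Q_i$ and differences of such sets.

\begin{claim}\label{cl:conc}
Let $S$ be blind, and let $g_e:\mathbb R_+\to[0,1]$ be fixed functions. Put
$Y=\sum_{e\in S}g_e(X_e)$ and $y=\sum_{e\in S}\E[g_e(X_e)]$. With probability at
least $1-n^{-100}$ we have $|Y-y|\le\sqrt{\lambda y}+\lambda$. In that case
\[
y\le2Y+3\lambda,\qquad Y\le2y+2\lambda,\qquad\text{and}\qquad
|Y-y|\le\Delta\ \text{ if }\min\{Y,y\}\le m.
\]
\end{claim}
\begin{proof}
Fix the coins of $\Pi$, and expose the durations in the order of probing. The next
element and its probing time are determined by the durations already exposed. So
$Y-y$ is a sum of martingale differences bounded by $1$, with total conditional
variance at most $y$. Freedman's inequality~\cite{F75} gives
$\Pr[|Y-y|\ge z,\ y\le v]\le2\exp(-z^2/(2v+2z/3))$. For
$v\in\{\lambda,2\lambda,4\lambda,\dots\}$ and $z=\sqrt{\lambda v/2}$, this is at
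most $2\exp(-\lambda/6)$. Since $y\le n$, a union bound over $O(\log n)$ values of
$v$ proves the first statement. The others follow using
$\sqrt{\lambda y}\le(\lambda+y)/2$.
\end{proof}

When concentration fails, we use the following crude bound.

\begin{claim}\label{cl:crude}
For a fixed set $S$ and any policy, let $T$ be the total time during which all $m$
slots hold elements of $S$. For any event $\mathcal B$,
$\E[T\,\mathbf 1_{\mathcal B}]\le n\sqrt{\Pr[\mathcal B]}\,\sum_{e\in S}\E[X_e]$.
\end{claim}
\begin{proof}
Let $X'$ be the second largest duration in $S$ (zero if $|S|<2$). Since $m\ge2$, at
each moment counted by $T$ some slot holds an element of duration at most $X'$. So
$T\le nX'$. Also $\E[X'^2]\le\sum_{e\ne f}\E[X_eX_f]\le(\sum_e\E[X_e])^2$, where
the sums are over $S$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Outline}

Section~\ref{sec:order} constructs an order on $V$ and gives lower bounds on $\opt$
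in terms of its prefixes. Section~\ref{sec:few} analyzes probing in this order and
proves Theorem~\ref{thm:few}. Section~\ref{sec:many} gives the adaptive policy and
proves Theorem~\ref{thm:many}.

\section{Ordering the Elements}\label{sec:order}

Throughout, $W$ denotes an integer power of two, possibly less than one. For each
$W$ we construct a set $J_W$ that omits little weight, and is no harder to probe
than any set that omits weight $W/2$. The scales relevant to $W$ are
\[
I_W=\{i\in\mathbb Z:\ 1/(nW)\le2^i\le n^{10}/W\},\qquad |I_W|\le\lambda.
\]
Let $R_W$ consist of the following elements.
\begin{enumerate}
\item[(R1)] All elements of weight at most $W/n$.
\item[(R2)] All elements with $x_e<1/2$, where $x\in[0,1]^V$ minimizes $\|x\|_+$
  subject to $\sum_ew_e(1-x_e)\le W/2$.
\item[(R3)] Split the elements with $W/n<w_e\le W$ into \emph{classes}, according
  to the power of two $\omega$ with $\omega<w_e\le2\omega$. For each class, each
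  $i\in I_W$ and each $f\in\{p_i,\mu_i\}$, take the $3W/\omega$ elements of the
  class with the largest values of $f$, or the whole class if it is smaller.
\end{enumerate}
Define $J_W=V\sm\bigcup_{W'\le W}R_{W'}$.

\begin{lemma}\label{lem:order}
The sets $J_W$ have the following properties.
\begin{enumerate}
\item[(a)] $w(V\sm J_W)=O(\lambda^2)W$, each element outside $J_W$ has weight at
  most $W$, and $\rho(J_W)\le n/W$.
\item[(b)] If $w(V\sm S)\le W/2$, then $\|J_W\|_+\le2\|S\|_+$.
\item[(c)] If $w(V\sm S)\le W$, $i\in I_W$ and $f\in\{p_i,\mu_i\}$, then
  $f(S)-f(J_W)\ge f(J_W\sm S)\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Rules (R1) and (R2) each take total weight at most $W$. Rule (R3) makes at most
$2\lambda^2$ selections, each of weight at most $6W$. Summing over $W'\le W$ gives
the first bound. No rule takes an element heavier than $W$. The last bound holds
because elements of $J_W$ weigh more than $W/n$ and $\sum_ew_e\rho_e=1$.

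(b) The set $S$ is feasible in (R2), and the indicator vector of $J_W$ is at most
$2x$.

(c) Every element of $J_W\sm S$ lies in some class. Consider a class that contains
such an element, and let $t=W/\omega$. The class has more than $3t$ elements, and
$S$ misses at most $t$ of them. Let $\gamma$ be the $3t$-th largest value of $f$ in
the class. The class contributes at most $t\gamma$ to $f(J_W\sm S)$, and at least
$2t\gamma$ to $f(S\sm J_W)$. Hence $f(S\sm J_W)\ge2f(J_W\sm S)$, which is the
claim.
\end{proof}

Part (a) and the inequality $4\E[X_e]\le\rho_e$ imply that
\begin{equation}\label{eq:top}
2^i\ge n/W\quad\Longrightarrow\quad
\|J_W\|_+\le2^i\ \text{ and }\ p_i(J_W)\le\mu_i(J_W)\le1/4.
\end{equation}
As $W$ decreases, $J_W$ grows from $\emptyset$ to $V$. Fix an order on $V$ in which
every $J_W$ is a prefix. We call $W$ a \emph{level} if $J_W\ne J_{2W}$, and we say
that the elements of $J_W\sm J_{2W}$ \emph{have level $W$}. There are at most $n$
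levels, and the elements of level $W$ have total weight $O(\lambda^2)W$.

\smallskip
{\bf Lower Bounds.} For a level $W$, let $\ell_W$ be the least integer $i$ with
$2^i\ge1/(nW)$ such that
\begin{equation}\label{eq:ell}
\|J_W\|_+\le2^{i+1},\qquad p_i(J_W)\le m+\Delta,\qquad \mu_i(J_W)\le4m+3\lambda.
\end{equation}
These conditions continue to hold for all $i\ge\ell_W$. By~\eqref{eq:top},
$2^{\ell_W}<2n/W$. Smaller levels have values $\ell_W$ that are at least as large.

In a run of $\Pi$, let $F_i=\{e:\max(C_e,4\E[X_e])\le2^i\}$. Then $F_i\sse Q_i$ and
$\|F_i\|_+\le2^i$. Let $\theta_W$ be the least integer $i$ with $2^i\ge1/(nW)$ and
$w(V\sm F_i)\le W/2$.

\begin{lemma}\label{lem:lower}
For each level $W$, w.h.p.\ $\theta_W\ge\ell_W$. Moreover, summing over the levels,
\[
\sum_WW\,\E[2^{\theta_W}]=O(\opt)\qquad\text{and}\qquad\sum_WW\,2^{\ell_W}=O(\opt).
\]
\end{lemma}
\begin{proof}
By~\eqref{eq:slots} and Claim~\ref{cl:conc}, w.h.p.\ every $i\in I_W$ satisfies
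\begin{equation}\label{eq:optmeans}
p_i(Q_i)\le m+\Delta\qquad\text{and}\qquad\mu_i(Q_i)\le4m+3\lambda.
\end{equation}
Suppose that this holds and that $\theta_W=i<\ell_W$. Then $i\in I_W$. Apply
Lemma~\ref{lem:order}(b) to $F_i$, and Lemma~\ref{lem:order}(c) to $Q_i$. This
gives~\eqref{eq:ell} at scale $i$, contradicting the choice of $\ell_W$.

Let $G(t)$ be the weight of the elements with $\max(C_e,4\E[X_e])>t$. The levels
with $2^{\theta_W}<2/(nW)$ contribute at most $2$ to $\sum_WW2^{\theta_W}$. Every
other level has $W<2G(t)$ for all $t\le2^{\theta_W-1}$. Since levels are distinct
powers of two,
\[
\sum_WW2^{\theta_W}\ \le\ 2+2\int_0^\infty\sum_{W<2G(t)}W\,dt\ \le\
2+8\sum_ew_e\max(C_e,4\E[X_e]).
\]
The expectation of the right side is $O(\opt)$. The last bound follows because
$\E[2^{\theta_W}]\ge2^{\ell_W}/2$.
\end{proof}

\section{Probing with Few Slots}\label{sec:few}

The \emph{list policy} probes the elements in the order of Section~\ref{sec:order},
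each as soon as both constraints allow. The next lemma bounds the probability that
it runs out of slots.

\begin{lemma}\label{lem:couple}
For each level $W$ and each $i\in I_W$, $\Pr[N_i(J_W)\ge m]\le\Pr[\theta_W>i]$.
\end{lemma}
\begin{proof}
Use the classes of (R3), and put each element heavier than $W$ in a class of its
own. Let $J'\supseteq J_W$ consist of the elements heavier than $W/n$ that (R3)
does not select for the function $p_i$.

We match the probes of $\Pi$ to members of $J'$. Suppose $\Pi$ probes $e$, and the
class of $e$ still has an unmatched member of $J'$. If $e$ is such a member, let
$e'=e$. Otherwise let $e'$ be such a member with the largest value of $p_i$. Mark
$e'$ as matched. We always have $p_i(e')\le p_i(e)$. Indeed, if $e'\ne e$, then
either $e$ was selected by (R3) for $p_i$, or $e$ was matched earlier as the
largest unmatched member.

If $e$ is $i$-long, set $\xi_{e'}=1$ with probability $p_i(e')/p_i(e)$. In all
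other cases set $\xi_{e'}=0$. Given the durations and coins of the earlier probes,
$\xi_{e'}$ has mean $p_i(e')$. So the variables $\xi$ are independent, and
$\xi(J')$ is distributed as $N_i(J')$.

Now suppose that $\theta_W\le i$. Let $S$ be the set that $\Pi$ probes before its
$m$-th $i$-long element, or $S=V$ if there is no such element. Members of $F_i$ are
$i$-short and are probed by time $2^i$. So they cannot follow $m$ elements that are
$i$-long, and $F_i\sse S$. Thus $w(V\sm S)\le W$, and in each class $S$ has at
least as many elements as $J'$. Hence all of $J'$ is matched to probes in $S$, and
$\xi(J')\le N_i(S)<m$. We conclude that
$\Pr[\theta_W\le i]\le\Pr[N_i(J')<m]\le\Pr[N_i(J_W)<m]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:few}]
Fix a level $W$, and let $T_W$ be the time at which the list policy probes the last
element of $J_W$. Between times $2^{\ell_W+1}$ and $T_W$ the outer constraint
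causes no delay, so all slots hold elements of $J_W$. Let $\iota$ be the least
$i\ge\ell_W$ with $N_i(J_W)<m$. Throughout that period some slot holds an
$\iota$-short element. Therefore $T_W\le2^{\ell_W+1}+2^\iota M_\iota(J_W)$.

Consider the event that $\iota\in I_W$, and that $M_i(J_W)=O(m+\lambda)$ for all
$i\in I_W$ with $i\ge\ell_W$. It fails with probability $O(n^{-9})$. This follows
from Markov's inequality at the top scale of $I_W$, and from~\eqref{eq:ell} and
Claim~\ref{cl:conc}. By Claim~\ref{cl:crude}, failure adds at most
$O(n\cdot n^{-4.5}\cdot n/W)=O(2^{\ell_W})$ to $\E[T_W]$. By
Lemma~\ref{lem:couple},
\[
\E[2^\iota\,\mathbf 1(\iota\in I_W)]\ \le\
2^{\ell_W}+\sum_{i\in I_W}2^i\Pr[\theta_W>i]\ \le\ 2^{\ell_W}+\E[2^{\theta_W}].
\]
So $\E[T_W]=O(m+\lambda)(2^{\ell_W}+\E[2^{\theta_W}])$. The cost of the list policy
is at most $\sum_ew_e\E[X_e]+\sum_WO(\lambda^2)W\,\E[T_W]$. By
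Lemma~\ref{lem:lower}, this is $O(\lambda^2(m+\lambda))\,\opt$.
\end{proof}

\section{Probing with Many Slots}\label{sec:many}

We now assume that $m\ge m_0=10^9\lambda^9$, and we set
\[
D=\frac m{1000\lambda^4},\qquad\Gamma=2\lambda D,\qquad
a=\big\lceil\sqrt{m/\lambda}\,\big\rceil.
\]
These choices ensure that
\begin{equation}\label{eq:params}
D\ge10\Delta,\quad a\ge10\lambda,\quad\Delta\le3\lambda a,\quad
15\lambda\Gamma\le\frac m2,\quad\sqrt{19\lambda^2\Gamma}+\lambda\le\frac a3,
\quad a\Delta=O(m).
\end{equation}

\subsection{Epochs}

Let $K_i$ be the union of the sets $J_W$ over the levels with $\ell_W\le i$. It is
either empty or equal to one of these sets. So~\eqref{eq:ell} gives
\begin{equation}\label{eq:K}
\|K_i\|_+\le2^{i+1},\qquad p_i(K_i)\le m+D,\qquad\mu_i(K_i)\le5m.
\end{equation}
Call scale $i$ \emph{open} if $p_i(K_{i-1})\le m-D$. An \emph{epoch} is an interval
$[b,c]$ of scales such that $b$ and $c+1$ are consecutive open scales. The first
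epoch begins at $\min_W\ell_W$, which is open. The last epoch begins at the first
open scale $b$ with $K_{b-1}=V$. By~\eqref{eq:top}, the number of scales involved
is polynomial in the input size.

For an epoch $[b,c]$, let $P$ be the longest prefix of $K_b$ with $p_b(P)\le m-D$.
Since $b$ is open, $K_{b-1}\sse P$. There are two cases.
\begin{itemize}
\item If $P=K_b$, the epoch is \emph{slack}. Then $b+1$ is open, so $c=b$. The last
  epoch is slack.
\item Otherwise the epoch is \emph{tight}. Its \emph{level} $W$ is the level of the
  first element after $P$. Then $J_{2W}\sse P\sse J_W\sse K_b$ and $\ell_W=b$. In
  particular, distinct tight epochs have distinct levels.
\end{itemize}
A tight epoch is short, and the long elements of $P$ nearly fill the slots
throughout it.

\begin{lemma}\label{lem:epoch}
Let $[b,c]$ be a tight epoch of level $W$. Then $2^c<n/W$, so that $[b,c]\sse I_W$
and $2^{c-b}\le n^2$. Moreover, $p_c(P)\ge m-\Gamma$. Finally, every set $S$ with
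$w(V\sm S)\le W$ and $p_c(S)\le m+\Gamma$ satisfies $p_c(P\sm S)\le2\Gamma$.
\end{lemma}
\begin{proof}
By the choice of $P$, $p_b(P)>m-D-1\ge m-2D$. For $b<i\le c$, scale $i$ is not open
and $P\sse K_{i-1}$. Hence
\[
p_{i-1}(P)-p_i(P)\ \le\ p_{i-1}(K_{i-1})-p_i(K_{i-1})\ \le\ 2D.
\]
So $p_i(P)\ge m-\Gamma$ for every $i\in[b,c]$ with $i<b+\lambda$. Suppose that some
$i\in[b,c]$ has $2^i\ge n/W$. Since $2^b\ge1/(nW)$, the first such $i$ is less than
$b+\lambda$. But~\eqref{eq:top} gives $p_i(P)\le1/4$, a contradiction. This proves
the first two statements. For the last one, Lemma~\ref{lem:order}(c) gives
\[
p_c(P\sm S)\le p_c(J_W\sm S)\le p_c(S)-p_c(J_W)\le(m+\Gamma)-(m-\Gamma).\qedhere
\]
\end{proof}

\subsection{The LP and How to Round It}

Fix a tight epoch $[b,c]$ of level $W$. Our LP has two parameters. The real number
$u$ is subtracted from the capacity. The scale $s\in[b,c+1]$ is the one by which
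all but $W/2$ of the weight is to be probed. For $s\le i\le c$, the vector
$x_i\in[0,1]^V$ describes the set probed by time $2^i$.
\begin{align}
\min\quad&W2^s+\textstyle\sum_{i=s}^c2^i\,w\cdot(\mathbf 1-x_i)\notag\\
\text{s.t.}\quad&p_i\cdot x_i\le m-u&&s\le i\le c\label{lp:1}\\
&p_i\cdot x_{i-1}+\tfrac14\,\mu_i\cdot(x_i-x_{i-1})\le m-u&&s<i\le c\label{lp:2}\\
&\mu_s\cdot x_s\le5m,\qquad w\cdot(\mathbf 1-x_s)\le W/2\label{lp:3}\\
&\|x_i\|\le2^i&&s\le i\le c\label{lp:4}\\
&\mathbf 0\le x_s\le x_{s+1}\le\dots\le x_c\le\mathbf 1.\notag
\end{align}
For $s=c+1$ there are no variables or constraints. Let $\varphi(u)$ be the least
optimal value over all $s$. The function $\varphi$ is non-decreasing, and
$0\le\varphi(u)\le W2^{c+1}\le2n$.

A \emph{plan} consists of a scale $s\in[b,c+1]$ and sets $A_s\sse\dots\sse A_c$.
Its \emph{cost} is $W2^s+\sum_{i=s}^c2^iw(V\sm A_i)$. The plan with $s=c+1$ is
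called \emph{empty}.

\begin{lemma}\label{lem:plan}
Given $u$, we can find in polynomial time a plan of cost at most $2\varphi(u)$ that
is either empty or satisfies $w(V\sm A_s)\le W$, $\mu_s(A_s)\le6m$, and
\begin{align*}
&\|A_i\|\le2^{i+1},\qquad p_i(A_i)\le m-u+3\lambda&&(s\le i\le c),\\
&p_i(A_{i-1})+\tfrac18\,\mu_i(A_i\sm A_{i-1})\le m-u+3\lambda&&(s<i\le c).
\end{align*}
\end{lemma}
\begin{proof}
Take an optimal pair $(s,x)$; we may assume $s\le c$. Let $x'=\max\{2x-1,0\}$
coordinatewise. Then $x'\le x$, $\mathbf 1-x'_i\le2(\mathbf 1-x_i)$ and
$\mathbf 0\le x'_i-x'_{i-1}\le2(x_i-x_{i-1})$. So $x'$ has value at most
$2\varphi(u)$, and it satisfies \eqref{lp:1}--\eqref{lp:3} with $\frac18$ in place
of $\frac14$ and $W$ in place of $W/2$. The support of $x'_i$ has norm at most
$2\|x_i\|\le2^{i+1}$.

Consider the LP with these relaxed constants. Delete~\eqref{lp:4}, and fix to zero
every variable that vanishes in $x'$. Let $x''$ be an optimal vertex. The variables
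of each element range over a simplex with integral vertices. These simplices are
linked by at most $2\lambda+1\le3\lambda$ constraints, so at most $3\lambda$
elements are fractional in $x''$. Let $A_i$ be the support of $x''_i$. This does
not increase the objective or the omitted weight. It increases each of the other
left-hand sides by at most $3\lambda$.
\end{proof}

{\bf The Core.} Compute this plan for every multiple $u$ of $a$ in
$[-\Delta,\Delta+4a]$. By~\eqref{eq:params} there are at most $7\lambda$ plans, and
all their sets satisfy $p_i(A_i)\le m+\Gamma$. Let $H$ be the union of the sets
$P\sm A_s$ over the nonempty plans. The \emph{core} of the epoch is $B=P\sm H$. It
is contained in every set of every plan. By Lemma~\ref{lem:epoch}, each plan
contributes at most $2\Gamma$ to $p_c(H)$. Therefore
\begin{equation}\label{eq:core}
w(H)\le7\lambda W,\qquad w_e\le W\ \text{ for all }e\in H,\qquad
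p_c(B)\ge m-15\lambda\Gamma.
\end{equation}
For a slack epoch we put $H=\emptyset$ and $B=P$. All these sets are deterministic,
and are computed before any element is probed.

\subsection{Bounding the Optimal Policy}

The \emph{offset} of a tight epoch is the random variable
\[
U=N_b(B)-p_b(B).
\]
By Claim~\ref{cl:conc}, w.h.p.\ $|U|\le\Delta$. We first show that $U$ determines,
up to a much smaller error, all the other deviations that matter in the epoch.

\begin{lemma}\label{lem:offset}
Let $S$ be blind and let $i\in[b,c]$. Then w.h.p.\ the following holds: if
$w(V\sm S)\le W$ and $p_i(S)\le m+\Gamma$, then $|N_i(S)-p_i(S)-U|\le a$.
\end{lemma}
\begin{proof}
Write
\[
N_i(S)=N_b(B)-\big(N_b(B)-N_i(B)\big)-N_i(B\sm S)+N_i(S\sm B).
\]
Claim~\ref{cl:conc} applies to each of the last three terms. Under the two
hypotheses, Lemma~\ref{lem:epoch} and~\eqref{eq:core} bound the corresponding sums
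of means:
\begin{align*}
p_b(B)-p_i(B)&\le p_b(P)-p_c(P)\le\Gamma,\\
p_i(B\sm S)&\le p_c(P\sm S)+p_i(P)-p_c(P)\le3\Gamma,\\
p_i(S\sm B)&=p_i(S)-p_i(B)+p_i(B\sm S)\le19\lambda\Gamma.
\end{align*}
By~\eqref{eq:params}, each of the three terms is within $a/3$ of its sum of means.
\end{proof}

It follows that a run of $\Pi$ is a solution to the LP for its own offset.

\begin{lemma}\label{lem:lp-opt}
Summing over the tight epochs, $\sum\E[\varphi(U-2a)]=O(\opt)$.
\end{lemma}
\begin{proof}
Fix a tight epoch. We show that w.h.p.
\begin{equation}\label{eq:phi}
\varphi(U-2a)\ \le\ W2^{\theta_W}+\sum_{i=b}^c2^iw(V\sm Q_i).
\end{equation}
We may assume that $\theta_W\ge\ell_W=b$, and that~\eqref{eq:optmeans} holds. If
$\theta_W>c$, take $s=c+1$. Otherwise take $s=\theta_W$, and let $x_i$ be the
indicator vector of $Q_i$. Constraints~\eqref{lp:3} and~\eqref{lp:4} then hold.

The hypotheses of Lemma~\ref{lem:offset} hold at scale $i$ for $Q_i$ when $i\ge s$,
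and for $Q_{i-1}$ when $i>s$. So w.h.p.
\[
p_i(Q_i)\le N_i(Q_i)-U+a\le m-U+a,\qquad p_i(Q_{i-1})\le N_i(Q_{i-1})-U+a.
\]
Also, by~\eqref{eq:slots} and Claim~\ref{cl:conc}, w.h.p.\
$\frac14\mu_i(Q_i\sm Q_{i-1})\le m-N_i(Q_{i-1})+\lambda$. Hence~\eqref{lp:1}
and~\eqref{lp:2} hold with $u=U-2a$, which proves~\eqref{eq:phi}.

Now take expectations and sum over the tight epochs. The terms $W2^{\theta_W}$
total $O(\opt)$ by Lemma~\ref{lem:lower}. Epochs are disjoint, so the other terms
total at most $2\,\opt$. There are at most $n$ tight epochs and $\varphi\le2n$, so
failures of~\eqref{eq:phi} add $o(1)$.
\end{proof}

Our policy will need a safety margin, and will pay up to $2\varphi(U+4a)$. The next
lemma shows that the margin costs only a constant factor, however steep $\varphi$
may be.

\begin{lemma}\label{lem:shift}
In each tight epoch,
$\E[\varphi(U+4a)]=O\big(\E[\varphi(U-2a)]+n^{-90}\big)$.
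\end{lemma}
\begin{proof}
Let $N=N_b(B)$ and $\sigma=p_b(B)$, so that $m/2\le\sigma\le m$. By~\eqref{eq:K}
and Markov's inequality, $p_b(e)\le1/2$ for all $e\in B$. Hence
\[
Z=\sum_{e\in B}\frac{p_b(e)}{1-p_b(e)}\,\big(1-N_b(e)\big)
\]
is a sum of independent variables in $[0,1]$, with mean $\sigma$. For every integer
$t$, independence gives
\[
\E[N\,\mathbf 1(N\ge t+1)]\ =\ \sum_{e\in B}p_b(e)\Pr[N_b(B\sm\{e\})\ge t]\ =\
\E[Z\,\mathbf 1(N\ge t)].
\]
Except with probability $\eta=2n^{-100}$, both $N$ and $Z$ are within $\Delta$ of
$\sigma$. So
\[
(\sigma-\Delta)\big(\Pr[N\ge t]-\eta\big)\ \le\ (\sigma+\Delta)\Pr[N\ge t+1]+n\eta.
\]
Thus $\Pr[N\ge t]\le(1+O(\Delta/m))\Pr[N\ge t+1]+2n\eta$. Apply this $6a$ times.
Since $a\Delta=O(m)$, we obtain, uniformly in $t$,
\[
\Pr[N+6a\ge t]=O\big(\Pr[N\ge t]+n^2\eta\big).
\]
The function $\psi(t)=\varphi(t-\sigma-2a)$ is non-decreasing, with values in
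$[0,2n]$. Integrating over its upper level sets gives
$\E[\psi(N+6a)]=O(\E[\psi(N)]+n^3\eta)$, as required.
\end{proof}

\subsection{The Adaptive Policy}

{\bf The Algorithm.} The elements of an epoch's set $H$ must still be unprobed when
that epoch begins. However, the plans of earlier epochs may include them. We
resolve this by simulation.

We first describe a virtual process in which an element can be \emph{reset}. Its
current copy is discarded, any slot held by that copy is freed, and it is replaced
by an unprobed copy with a fresh independent duration. Each epoch begins by
resetting its set $H$. These sets are known in advance, so we know which copy of
each element is the last. The last copy is the real element. Whenever the process
probes an earlier copy, the real policy samples a duration, and leaves the slot
idle until that copy completes or is discarded. Within any one epoch, the current
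copies have independent durations with the given distributions.

A \emph{round on $S$} probes the unprobed current copies of the elements of $S$, in
uniformly random order, each as soon as a slot is free. The round ends with its
last probe. The full process is Algorithm~\ref{alg:main}.

\begin{algorithm}[h!]
\caption{Probing with Many Slots}\label{alg:main}
\begin{algorithmic}[1]
\FOR{each epoch $[b,c]$, in increasing order}
  \STATE Reset the elements of $H$.
  \FOR{$i=b,\dots,c$ (this iteration is \emph{phase $i$})}
    \STATE Wait for time $2^{i+1}$.\label{step:wait}
    \IF{$i=b$}
      \STATE Run a round on $B$. Then wait for time $2^b$, which reveals $N_b(B)$.
      \STATE If the epoch is tight and $|U|\le\Delta$, adopt the plan for the least
        multiple $u$ of $a$ with $u\ge U+3a$. Otherwise adopt the empty plan.
    \ENDIF
    \IF{$i\ge s$ in the adopted plan}
      \STATE Run a round on $A_i\cap K_c$.
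    \ENDIF
  \ENDFOR
\ENDFOR
\end{algorithmic}
\end{algorithm}

{\bf The Analysis.} Earlier epochs probe only elements of $K_{b-1}\sse P$. So after
the reset, the set of elements whose current copy has been probed lies in $B$. It
equals $B$ after the first round of the epoch, and $A_i\cap K_c$ after a later
round in phase $i$. These sets have norm at most $2^{i+1}$, by~\eqref{eq:K} and
Lemma~\ref{lem:plan}, and they contain all the real probes. So the wait in
Step~\ref{step:wait} ensures the outer constraint. The inner constraint holds by
the definition of a round. The last epoch has $B=V$, so every real element is
probed. The policy runs in polynomial time.

We next bound the length of a round.

\begin{lemma}\label{lem:round}
Fix all durations. Consider a round on $S$ that begins when the probed set is
$S^0\sse S$. Suppose that $N_i(S)<m$, and let $k=m-N_i(S^0)$. Then the expected
length of the round is $O(\lambda)\,2^i\big(1+M_i(S\sm S^0)/k\big)$.
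\end{lemma}
\begin{proof}
For $e\in S\sm S^0$, let $k_e\ge1$ be $m$ minus the number of $i$-long elements of
$S$ probed before $e$. Group these elements by $d=\lfloor\log_2k_e\rfloor$. The
groups are consecutive in the order of probing. While the next element to be probed
is in group $d$, all slots are busy, and at least $2^d$ of them hold $i$-short
elements. After the first $2^i$ units of this period, those elements all belong to
group $d$. So the round has length at most
\[
(1+\log_2m)\,2^i+2\sum_{e\in S\sm S^0:\ X_e\le2^i}X_e/k_e.
\]
For an $i$-short element $e$, the value $k_e$ is uniform on $\{k-h,\dots,k\}$,
where $h=N_i(S\sm S^0)<k$. Hence
$\E[1/k_e]\le\frac1k\sum_{j=1}^k\frac1j=O(\lambda/k)$.
\end{proof}

Let $\tau_i$ be the length of phase $i$.

\begin{lemma}\label{lem:phase}
In each epoch, w.h.p.\ the durations are such that every phase $i$ of the epoch has
$\E[\tau_i\mid\text{all durations}]=O(\lambda^5)\,2^i$.
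\end{lemma}
\begin{proof}
A phase has at most two rounds, and its waits take time at most $3\cdot2^i$. By
Lemma~\ref{lem:round}, it suffices to show that each round has $N_i(S)<m$ and
$M_i(S\sm S^0)/k=O(m/D)$. We apply Claim~\ref{cl:conc} and Lemma~\ref{lem:offset}
to the sets of all the plans at once. These are $O(\lambda^2)$ fixed sets, so all
the bounds below hold together w.h.p.

For the round on $B$, we have $N_b(B)\le m-D+\Delta\le m-D/2$. Also $M_b(B)=O(m)$
by~\eqref{eq:K}.

Now let $u\ge U+3a$ be the parameter of an adopted nonempty plan.
Lemmas~\ref{lem:plan} and~\ref{lem:offset} give
\[
N_i(A_i)\ \le\ p_i(A_i)+U+a\ \le\ m-2a+3\lambda\ <\ m.
\]
In phase $s$ the round begins from $S^0=B$, so $k\ge D/2$, while $M_s(A_s)=O(m)$.
In a phase $i>s$, the same two lemmas give
\[
k\ \ge\ m-N_i(A_{i-1})\ \ge\ m-p_i(A_{i-1})-U-a\ \ge\
\tfrac18\,\mu_i(A_i\sm A_{i-1})+a.
\]
Therefore $M_i(A_i\sm A_{i-1})\le2\mu_i(A_i\sm A_{i-1})+2\lambda\le16k$.
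\end{proof}

Call an element \emph{pending} if its real copy has not been probed. Let $\Omega_i$
be the pending weight at the start of phase $i$. It depends on the durations, but
not on the random orders used in the rounds.

\begin{lemma}\label{lem:pending}
$\E[\sum_i2^i\Omega_i]=O(\lambda^2)\,\opt$. Moreover, in every run, an element $e$
that is pending at the start of phase $i$ satisfies $2^i\le8n^3/w_e$.
\end{lemma}
\begin{proof}
Charge $2^iw_e$ whenever $e$ is pending at the start of phase $i+1$. The total
charge is half of $\sum_i2^i\Omega_i$. Each charge falls under at least one of the
following cases.
\begin{itemize}
\item Case I: $e\notin K_i$. Then $i<\ell_W$, where $W$ is the level of $e$. These
  charges total $O(\lambda^2)\sum_WW2^{\ell_W}$.
\item Case II: $e$ lies in the set $H$ of an epoch with $b>i$. By~\eqref{eq:core},
  and since $b=\ell_W$ for the level $W$ of that epoch, these charges total
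  $O(\lambda)\sum_WW2^{\ell_W}$.
\item Case III: scale $i$ lies in a tight epoch, and either $i<s$ and $e\notin B$,
  or $i\ge s$ and $e\notin A_i$. We have $V\sm B\sse(V\sm J_{2W})\cup H$, which has
  weight $O(\lambda^2)W$. So the charges in this epoch total $O(\lambda^2)$ times
  the cost of the adopted plan. That cost is at most $2\varphi(U+4a)$ if
  $|U|\le\Delta$, which holds w.h.p., and at most $2n$ otherwise.
\end{itemize}
The first two cases are bounded by Lemma~\ref{lem:lower}. The offset of the current
copies has the same distribution as the offset in a run of $\Pi$. So the third case
is bounded by Lemmas~\ref{lem:lp-opt} and~\ref{lem:shift}.

For the second statement, let $W'$ be the level of $e$. By
Lemma~\ref{lem:order}(a), $W'\ge w_e/2$, and so $2^{\ell_{W'}}<4n/w_e$. Call an
epoch \emph{late} if $2^b\ge4n/w_e$. The first epoch is not late. In a late epoch,
$J_{W'}\sse K_b$, and~\eqref{eq:top} gives $e\in J_{W'}\sse P$. If the epoch is
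tight, its level satisfies $W<n/2^b<w_e$, so $e\notin H$. Hence $e$ is never reset
in a late epoch, and it is no longer pending after the first phase of the first
late epoch. By Lemma~\ref{lem:epoch}, the phases of epochs that are not late have
$2^i\le4n^3/w_e$. The bound follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:many}]
The expected cost of the policy is at most
$\sum_ew_e\E[X_e]+\sum_i\E[\tau_i\Omega_i]$. The first sum is at most $\opt$. Let
$\mathcal B_i$ be the event that the conclusion of Lemma~\ref{lem:phase} fails in
the epoch $[b,c]$ containing $i$. Conditioning on the durations and using
Lemma~\ref{lem:pending},
\[
\sum_i\E\big[\tau_i\Omega_i(1-\mathbf 1_{\mathcal B_i})\big]\ \le\
O(\lambda^5)\,\E\Big[\sum_i2^i\Omega_i\Big]\ =\ O(\lambda^7)\,\opt.
\]

It remains to account for the failures. During a round of phase $i$, all slots hold
current copies of elements of $K_c$. By~\eqref{eq:K} and Lemma~\ref{lem:epoch},
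$\sum_{e\in K_c}\E[X_e]\le n2^c\le n^32^i$. So Claim~\ref{cl:crude} gives
$\E[\tau_i\mathbf 1_{\mathcal B_i}]=O(n^{-41})\,2^i$. By the second statement of
Lemma~\ref{lem:pending},
\[
\sum_i\E[\tau_i\Omega_i\mathbf 1_{\mathcal B_i}]\ \le\
O(n^{-41})\sum_ew_e\sum_{i:\,2^i\le8n^3/w_e}2^i\ =\ O(n^{-37}).
\]
Since $\opt\ge1/4$, the total cost is $O(\lambda^7)\,\opt$.
\end{proof}

To obtain Theorem~\ref{thm:main}, and with it Corollary~\ref{cor:sched}, use the
list policy when $m<m_0$ and Algorithm~\ref{alg:main} otherwise.

\medskip\noindent
{\bf Remark:} Finite support is needed only to represent the input. The policy uses
the numbers $\E[X_e]$, $p_i(e)$ and $\mu_i(e)$, together with independent samples
of the durations. So the guarantee holds for all distributions with finite means.

\end{document}
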